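\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Global controllability of the derivative NLS equation]
{Small-time global exact controllability of the derivative nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

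\begin{document}

\begin{abstract}
We show that the derivative nonlinear Schr\"odinger equation can be steered from any state to any other state in any positive time. The control acts either at the endpoints of a bounded interval or in an arbitrary nonempty open subset of the circle. The two states may have any size and may lie in any Sobolev space $H^s$, $s\geq 0$, including the scaling-critical space $L^2$. The main step is an explicit construction. By means of $O(N)$ Darboux transformations, we add to a given solution a train of solitons with speeds of order $N$. The train leaves the initial state on the interval unchanged, and its passage translates the solution by a prescribed distance, up to an error which vanishes as $N\to\infty$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derivative nonlinear Schr\"odinger (DNLS) equation
\begin{align}\label{dnls}
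iu_t+u_{xx}+i(|u|^2u)_x=0
\end{align}
models Alfv\'en waves in plasmas and the self-steepening of optical pulses. Kaup and Newell \cite{KN} found its Lax pair. The scaling symmetry of \eqref{dnls} preserves the $L^2$ norm, and integrability is the basis of the large-data theory. On the line, the equation is globally well-posed in $H^s$ for $s\geq 1/2$ by work of Takaoka \cite{T} and of Bahouri and Perelman \cite{BP}, and for $s\geq 0$ by work of Harrop-Griffiths, Killip, Ntekoume, and Vi\c{s}an \cite{HKNV}. Below $H^{1/2}$ the flow is not uniformly continuous on bounded sets \cite{BL}.

This paper concerns the \emph{exact controllability problem} for \eqref{dnls}. Given two states $u_0,u_1$ and a time $T>0$, one looks for boundary values, or for a force with prescribed support, which carry $u_0$ to $u_1$ in time $T$.

Most results on this problem for Schr\"odinger equations are of one of two kinds:
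\begin{enumerate}[$(i)$]
\item The time is arbitrary and the states are small. See Rosier and Zhang \cite{RZ1,RZ2} for semilinear equations. For Hamiltonian equations with derivatives in the nonlinearity, see Baldi, Haus, and Montalto \cite{BHM} and Iandoli and Niu \cite{IN}, who work at high regularity.
\item The states are large and the time depends on their size. See Dehman, G\'erard, and Lebeau \cite{DGL} and Laurent \cite{L}. Here the solution is damped until it is small, and the nonlinearity contains no derivatives.
\end{enumerate}
The problem of \emph{small-time global} controllability asks whether both restrictions can be dropped at once. For the nonlinear Schr\"odinger equation on a torus, a positive answer was recently given in \cite{STG} by WKB expansions and the return method. For \eqref{dnls} we know of no earlier controllability result for large states, even in large time, and of none in $L^2$, even for small states.

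We solve the problem for \eqref{dnls} in the whole range $s\geq0$:
\begin{itemize}
\item Theorem \ref{boundaryth} treats \emph{boundary control}. Any two elements of $H^s(0,L)$ are the values at $t=0$ and $t=T$ of a solution on $[0,L]\times[0,T]$.
\item Theorem \ref{circleth} treats \emph{internal control}. Any two $H^s$ functions on the circle are joined in time $T$ by a solution which is forced only in a prescribed open set.
\end{itemize}

The proof uses the displacement which a wave suffers when a soliton passes through it. A soliton of speed comparable to $N$ and width comparable to $1/N$ displaces a fixed wave by an amount of order $1/N$. A train of $O(N)$ such solitons can therefore move the wave any given distance, and it does so in a time which tends to zero as $N\to\infty$. Two difficulties arise. The equation is not translation-dominated to this order in any obvious way, since each soliton also contributes cubic terms of size $1/N$; we show that these cancel. In addition, the solitons are large and interact strongly with one another. We never estimate the train while it is inside the interval. It is enough to examine an exact formula before it enters and after it has left.

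Several ingredients come from earlier work. Passing through a large auxiliary solution is the idea of Coron's return method \cite{C}. The Darboux transformation of \eqref{dnls} was developed in \cite{I,S,XHW}; up to a sign, we use it in the form given by Pelinovsky, Saalmann, and Shimabukuro \cite{PSS}. Adding solitons one at a time, and simplifying the resulting algebraic system when the norming constants are exponentially large or small, is a technique of long-time asymptotics; see Fokas and Its \cite{FI} and Huang and Lenells \cite{HL}. B\"acklund transformations have long been viewed as discretizations of continuous flows \cite{LB}, and commuting flows with a large spectral parameter were used as approximations by Killip and Vi\c{s}an \cite{KV}. Our linear control lemma is a Sobolev space version of a special case of the uncertainty principle of Amrein and Berthier \cite{AB}.

\subsection{Organization of the paper}
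Section \ref{laxsec} contains the Lax pair, the Darboux transformation, and the facts about the flow on the line that we quote. The theorems are stated in Section \ref{mainsec}, where Theorem \ref{circleth} is also deduced from Theorem \ref{boundaryth}. Section \ref{overviewsec} reduces Theorem \ref{boundaryth} to three propositions. The central one is proved in Sections \ref{translationsec} and \ref{trainsec}, and the other two in Section \ref{endsec}.

\subsection{Notation}
\begin{enumerate}[$-$]
\item $I=[0,L]$, where $L>0$ is fixed, and $H^s(I)$ is the space of restrictions to $I$ of functions in $H^s(\R)$.
\item $k\geq4$ is a fixed integer, $\|\cdot\|$ is the norm of the algebra $H^k(\R)$, and $B_R$ is the closed ball of radius $R$ about $0$ in $H^k(\R)$.
\item $D=-i\partial_x$ has symbol $\xi$, and $S(t)=e^{it\partial_x^2}$.
\item $\sigma_2=\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Vectors in $\C^2$ are columns, although we write them as rows.
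\item Differentiability of maps between complex spaces is meant in the real sense.
\item $C$ denotes positive constants which are independent of the large parameters $z$ and $N$ and of the index $j$.
\end{enumerate}

\section{Lax pair and Darboux transformation}\label{laxsec}

\subsection{Lax pair}
Let $Q=\left(\begin{smallmatrix}0&u\\-\bar u&0\end{smallmatrix}\right)$ and, for $\lambda\in\C$,
\begin{align}\label{UV}
\begin{split}
U&=-i\lambda^2\sigma_3+\lambda Q,\\
V&=-2i\lambda^4\sigma_3+2\lambda^3Q+i\lambda^2|u|^2\sigma_3+\lambda\big(i\sigma_3Q_x-|u|^2Q\big).
\end{split}
\end{align}
Equation \eqref{dnls} is equivalent to $U_t-V_x+[U,V]=0$, which expresses the compatibility of
\begin{align}\label{lax}
\psi_x=U\psi,\qquad \psi_t=V\psi .
\end{align}
Both $U$ and $V$ are traceless, vanish at $\lambda=0$, and obey the symmetries
\begin{align}\label{symm}
X(\lambda)=\sigma_3X(-\lambda)\sigma_3=\sigma_2\overline{X(\bar\lambda)}\sigma_2 .
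\end{align}
We call $u$ a \emph{regular solution} if it solves \eqref{dnls} on $\R\times[0,\tau]$ and belongs to $C([0,\tau];H^k_{\rm loc}(\R))$. Then $u_t\in C([0,\tau];H^{k-2}_{\rm loc})$, and \eqref{lax} has a unique solution with a given value at one point. This solution lies in $C([0,\tau];H^{k+1}_{\rm loc})\cap C^1([0,\tau];H^{k-1}_{\rm loc})$.

\subsection{Darboux transformation}
Let $\im z>0$ and let $\mu$ be the square root of $z$ in the first quadrant. For $\eta=(\eta_1,\eta_2)\neq0$, set
\begin{align}\label{dGb}
d=\mu|\eta_1|^2+\bar\mu|\eta_2|^2,\qquad G=\frac{\bar d}{d},\qquad b=-\frac{(z-\bar z)\eta_1\bar\eta_2}{d},
\end{align}
and
\begin{align}\label{Mdef}
M(\lambda)=\begin{pmatrix}\lambda^2G-|z| & \lambda b\\ -\lambda\bar b & \lambda^2\bar G-|z|\end{pmatrix}.
\end{align}
Since $|d|\geq|\eta|^2\re\mu$, the functions $G$ and $b$ are smooth and bounded. They depend only on the complex line spanned by $\eta$. Direct substitution gives $M(\mu)\eta=0$, and $M$ obeys \eqref{symm}. As $\det M$ is monic of degree four, it follows that
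\begin{align}\label{detM}
\det M(\lambda)=(\lambda^2-z)(\lambda^2-\bar z).
\end{align}
The \emph{Darboux transform} of $u$ by $(z,\eta)$ is
\begin{align}\label{darboux}
\tilde u=G^2u+2iGb .
\end{align}
The next lemma is known \cite{I,S,XHW,PSS}. We include a proof because we use it without decay assumptions.

\begin{lemma}[Darboux transformation]\label{darbouxlemma}
Let $u$ be a regular solution and let $\eta\neq0$ solve \eqref{lax} at $\lambda=\mu$. Then $\tilde u$ is a regular solution, and $\psi\mapsto M\psi$ maps solutions of \eqref{lax} for $u$ to solutions of \eqref{lax} for $\tilde u$. The last assertion also holds for the $x$-part of \eqref{lax} alone, when $u\in H^k_{\rm loc}(\R)$ is a function of $x$ only and $\eta$ solves the $x$-part.
\end{lemma}

\begin{proof}
Put $\tilde U=(M_x+MU)M^{-1}$ and $\tilde V=(M_t+MV)M^{-1}$. The zero of $\det M$ at $\mu$ is simple, so the residue of $M^{-1}$ there has range $\C\eta$. At $\lambda=\mu$ we have $(M_x+MU)\eta=(M\eta)_x=0$, and similarly for $t$. Hence $\tilde U$ and $\tilde V$ have no pole at $\mu$. By \eqref{symm} and \eqref{detM} they are polynomials in $\lambda$. They obey \eqref{symm}. They are traceless and vanish at $\lambda=0$, because $\det M$ and $M(0)$ do not depend on $(x,t)$. Their leading terms are those of $U$ and $V$, because the leading coefficient of $M$ is diagonal.

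It follows that $\tilde U=-i\lambda^2\sigma_3+\lambda\tilde Q$, where $\tilde Q$ has the same form as $Q$. The coefficient of $\lambda^3$ in $M_x+MU=\tilde UM$ shows that $\tilde Q_{12}$ is the function \eqref{darboux}. This proves the assertion about the $x$-part.

It also follows that
$$\tilde V=-2i\lambda^4\sigma_3+\lambda^3V_3+i\lambda^2m\sigma_3+\lambda V_1$$
with $V_1,V_3$ off-diagonal and $m$ scalar. Being a gauge transform of $(U,V)$, the pair $(\tilde U,\tilde V)$ satisfies $\tilde U_t-\tilde V_x+[\tilde U,\tilde V]=0$. The coefficient of $\lambda^5$ in this identity gives $V_3=2\tilde Q$. Therefore
$$\tfrac12\tr\tilde V^2=-4\lambda^8+4(m-|\tilde u|^2)\lambda^6+O(\lambda^4),\qquad\lambda\to\infty.$$
On the other hand, $\tilde V=MVM^{-1}+O(1)$ and $\frac12\tr V^2=-4\lambda^8+O(\lambda^4)$. Thus $m=|\tilde u|^2$. The coefficient of $\lambda^3$ now gives $V_1=i\sigma_3\tilde Q_x-|\tilde u|^2\tilde Q$, and the coefficient of $\lambda$ is equation \eqref{dnls} for $\tilde u$. The regularity of $\tilde u$ follows from \eqref{darboux}.
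\end{proof}

\subsection{The flow on the line}\label{flowsubsec}
We quote the following results.
\begin{enumerate}[(F1)]
\item For every $s\geq0$, the flow of \eqref{dnls} on Schwartz functions extends to a continuous map $(t,f)\mapsto\Phi_tf$ from $\R\times H^s(\R)$ to $H^s(\R)$ \cite{T,BP,HKNV}.
\item If $f\in L^2(\R)$, then $u(t)=\Phi_tf$ solves \eqref{dnls} in the sense of distributions, and $\chi u\in L^2_{\rm loc}(\R;H^{1/2}(\R))$ for every $\chi\in C_c^\infty(\R)$ \cite{HKNV}. The estimate in \cite{HKNV} is stated for Schwartz data, uniformly on bounded equicontinuous subsets of $L^2$, and it extends to $L^2$ data by Fatou's lemma. Interpolation gives $u\in L^4_{\rm loc}(\R^2)$.
\item Let $s\geq1/2$ and $(\cG f)(x)=\exp\big(i\int_{-\infty}^x|f|^2\big)f(x)$. If $f\in H^s(\R)$, then $v(t)=\cG\Phi_tf$ solves
$$iv_t+v_{xx}=iv^2\bar v_x-\tfrac12|v|^4v.$$
On a time interval determined by $\|f\|_{H^s}$, this solution is obtained by contraction in a Bourgain space $X^{s,\beta}$ with $\beta>1/2$, on which the two nonlinear terms of Duhamel's formula are bounded real-multilinear maps \cite{T}.
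\end{enumerate}

\begin{lemma}\label{flowlemma}
\begin{enumerate}[$(a)$]
\item If $f\in H^s(\R)$ with $s\geq1/2$, then $(\Phi_tf)|_I\in H^{s+1/2}(I)$ for almost every small $t>0$.
\item For each $\tau>0$, the map $\Phi_\tau$ is $C^1$ near $0$ in $H^k(\R)$, with derivative $S(\tau)$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local smoothing estimate for $S(t)$ \cite{KPV} transfers to $X^{s,\beta}$ when $\beta>1/2$. Hence $v\in L^2_tH^{s+1/2}(I)$ in (F3). Since $\Phi_tf=\exp\big(-i\int_{-\infty}^x|v|^2\big)v$ and $H^{s+1/2}(I)$ is an algebra, $(a)$ follows. By (F3), the short-time flow for $v$ is real analytic near $0$, and its derivative at $0$ is the free flow. The maps $\cG^{\pm1}$ are real analytic on $H^k(\R)$, with derivative equal to the identity at $0$. Composing finitely many short-time flows gives $(b)$.
\end{proof}

\section{Main results}\label{mainsec}

\subsection{Boundary control}
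As is customary when the control acts on the whole boundary, we construct a solution and let its boundary values be the controls.

\begin{definition}
An \emph{$H^s$-trajectory} on $[t_0,t_1]$ is a function
$$u\in C([t_0,t_1];H^s(I))\cap L^3(I\times[t_0,t_1])$$
which satisfies \eqref{dnls} in the sense of distributions in $(0,L)\times(t_0,t_1)$.
\end{definition}

\begin{theorem}[Global controllability on an interval]\label{boundaryth}
Let $L>0$, $T>0$, and $s\geq0$. For any $u_0,u_1\in H^s(I)$ there is an $H^s$-trajectory $u$ on $[0,T]$ such that
$$u(\cdot,0)=u_0,\qquad u(\cdot,T)=u_1 .$$
If $s\geq2$, then $u$ is the only solution of \eqref{dnls} in $C([0,T];H^2(I))$ with initial value $u_0$ and Dirichlet controls $g_0(t)=u(0,t)$ and $g_L(t)=u(L,t)$.
\end{theorem}
\begin{proof}
See Sections \ref{overviewsec}--\ref{endsec}.
\end{proof}

\subsection{Internal control}

\begin{theorem}[Global controllability on the circle]\label{circleth}
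Let $\T=\R/\ell\Z$ with $\ell>0$, let $\omega\subset\T$ be open and nonempty, and let $T>0$ and $s\geq0$. For any $u_0,u_1\in H^s(\T)$ there are a force $F\in L^1([0,T];H^{-2}(\T))$, supported in $\omega\times[0,T]$, and a function $u\in C([0,T];H^s(\T))\cap L^3(\T\times[0,T])$ such that
\begin{align}\label{forced}
iu_t+u_{xx}+i(|u|^2u)_x=F,\qquad u(\cdot,0)=u_0,\qquad u(\cdot,T)=u_1 .
\end{align}
If $s>1/2$, then $F\in C([0,T];H^{s-1}(\T))$. If $s\geq2$, then $u$ is the only solution in $C([0,T];H^2(\T))$ with force $F$ and initial value $u_0$.
\end{theorem}

\begin{proof}
After a rotation, $\omega$ contains the image of $[-\delta,\delta]$ for some $0<\delta<\ell/2$. Regard $u_0,u_1$ as periodic functions. Theorem \ref{boundaryth}, applied on the interval $[-\delta,\ell+\delta]$, gives a trajectory $q$ which joins them. Choose $\chi\in C_c^\infty(-\delta,\ell+\delta)$ with $\sum_{m\in\Z}\chi(\cdot+m\ell)=1$, and let
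$$u(x,t)=\sum_{m\in\Z}(\chi q)(x+m\ell,t).$$
Then $u$ has the required initial and final values, and it satisfies \eqref{forced} with
$$F=i(|u|^2u)_x+\sum_{m\in\Z}\big(2\chi'q_x+\chi''q-i\chi(|q|^2q)_x\big)(\cdot+m\ell).$$
Since $u=q$ for $\delta<x<\ell-\delta$, the force vanishes there. Its regularity follows from the formula, because $L^1(\T)\subset H^{-1}(\T)$ and because $H^s$ is an algebra for $s>1/2$. Uniqueness follows from the energy identity \eqref{energy} below, which also holds on $\T$.
\end{proof}

\begin{remark}[Related equations]
Theorem \ref{boundaryth} also holds for
$$iw_t+w_{xx}+i(|w|^2w)_x=\gamma|w|^2w,\qquad\gamma\in\R.$$
Indeed, the substitution $u(x,t)=e^{i(\gamma x-\gamma^2t)}w(x-2\gamma t,t)$ leads to \eqref{dnls}, and one applies the theorem on a longer interval.

For $s\geq2$, controllability holds as well for
$$iw_t+w_{xx}=i(2\nu-2)|w|^2w_x+i(2\nu-1)w^2\bar w_x+\big(\tfrac{\nu}{2}-\nu^2\big)|w|^4w,\qquad \nu\in\R,$$
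which includes the Chen--Lee--Liu ($\nu=1/2$) and Gerdjikov--Ivanov ($\nu=1$) equations. Here one sets $w=e^{i\nu\theta}u$, where $\theta_x=|u|^2$ and $\theta_t=-2\im(\bar uu_x)-\frac32|u|^4$. This produces the desired final state up to a constant phase. Our trajectory vanishes at $t=T/2$, so the phase can be removed by multiplying the second half of $w$ by a constant.
\end{remark}

\begin{remark}[Scope]
Theorem \ref{boundaryth} uses both endpoints, and we give no bound on the size of the controls. We do not claim that the regularity of $F$ is optimal. For $s<2$ we make no uniqueness statement for the controlled problem. The trajectory is nevertheless made up of finitely many pieces, each of which is the restriction to $I$ of an orbit of $\Phi_t$ or of a classical solution on the line.
\end{remark}

\section{Proof of Theorem \ref{boundaryth}: Overview}\label{overviewsec}

We drive a given state to zero in three stages, which make it smooth, then small, and finally zero.

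\begin{proposition}[Gain of regularity]\label{smoothprop}
Let $0\leq s\leq k$, $u_0\in H^s(I)$, and $\tau>0$. For some $\tau'\in[0,\tau]$ there is an $H^s$-trajectory on $[0,\tau']$ which starts at $u_0$ and ends in $H^k(I)$.
\end{proposition}

\begin{proposition}[Removal of a large state]\label{sweepprop}
Let $u_0\in H^k(I)$, $\tau>0$, and $\epsilon>0$. There is a regular solution $u$ on $\R\times[0,\tau]$ such that $u(\cdot,0)|_I=u_0$ and $\|u(\cdot,\tau)\|_{H^k(I)}<\epsilon$.
\end{proposition}

\begin{proposition}[Removal of a small state]\label{localprop}
For each $\tau>0$ there is an $\epsilon>0$ with the following property. If $\|u_0\|_{H^k(I)}<\epsilon$, then $u_0$ has an extension $f\in H^k(\R)$ such that $\Phi_\tau f$ vanishes on $I$.
\end{proposition}

\subsection{Existence}
Choose $k\geq\max(4,s)$ and $\tau=T/6$, and take $\epsilon$ from Proposition \ref{localprop}. Trajectories on adjacent time intervals which agree at the common endpoint form a single trajectory. The three propositions, followed by the zero solution, therefore give an $H^s$-trajectory on $[0,T/2]$ from $u_0$ to $0$. In the same way, we obtain a trajectory $q$ on $[0,T/2]$ from $\overline{u_1(L-\cdot)}$ to $0$. The function $\overline{q(L-x,T-t)}$ again solves \eqref{dnls}, and it joins $0$ to $u_1$ on $[T/2,T]$.

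\subsection{Uniqueness}
Let $u,\tilde u\in C([0,T];H^2(I))$ be solutions with the same initial and Dirichlet values, and let $y=u-\tilde u$. Then $|u|^2u-|\tilde u|^2\tilde u=c_1y+c_2\bar y$, where
$$c_1=2\int_0^1|\tilde u+\theta y|^2d\theta,\qquad c_2=\int_0^1(\tilde u+\theta y)^2d\theta .$$
The function $c_1$ is real, and $\partial_xc_1$ and $\partial_xc_2$ are bounded. Integration by parts gives
\begin{align}\label{energy}
\frac{d}{dt}\int|y|^2dx=-\re\int\big(|y|^2\partial_xc_1+\bar y^2\partial_xc_2\big)dx,
\end{align}
so $y=0$ by Gronwall's inequality. It remains to prove the three propositions.

\section{Proof of Theorem \ref{boundaryth}: Approximate translations}\label{translationsec}

This section deals with Darboux transforms by solutions of \eqref{lax} which decay at one end of the line. For large $z$ they are close to small translations.

\subsection{Decaying solutions}
Let $\cS=\{z\neq0 : |\im z|\geq|z|/2\}$. For $z\in\cS$, define
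$$\cR_z=\Big(1+\frac{D}{2\bar z}\Big)^{-1}.$$
This operator has norm at most $2$ on every $H^m(\R)$, and it tends strongly to the identity as $z\to\infty$ in $\cS$. Fix $R>0$. If $q\in B_R$ and $z\in\cS$ is large in terms of $R$, the equation
\begin{align}\label{heq}
h=\cR_z\Big(q-\frac{\bar qh^2}{4\bar z}\Big)
\end{align}
has a unique solution $h=h_z(q)\in B_{3R}$, by contraction. The map $h_z$ is smooth, its Lipschitz constant on $B_R$ is bounded uniformly in $z$, and
\begin{align}\label{hlimit}
h_z(q)\to q\quad\text{as $z\to\infty$, uniformly for $q$ in compact subsets of $B_R$.}
\end{align}
The same construction works in $H^{k-2}(\R)$ and gives the same function. We define
\begin{align}\label{Ddef}
\cD_z(q)=\frac{\bar z}{z}\,\frac{\bar e^2}{e^2}\,q+\Big(1-\frac{\bar z}{z}\Big)\frac{\bar e}{e^2}\,h,
\qquad\text{where}\quad h=h_z(q),\quad e=1+\frac{|h|^2}{4z}.
\end{align}

\begin{lemma}[Decaying solutions]\label{decaylemma}
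Let $q\in B_R$, let $z\in\cS$ be large with $\im z>0$, and let $\mu$ be its square root in the first quadrant. Put
\begin{align}\label{wvdef}
w=w_z(q)=-\frac{i}{2\mu}\overline{h_z(q)},\qquad v=v_z(q)=-\frac{i}{2\mu}h_{\bar z}(q).
\end{align}
Then the following hold for \eqref{lax} with $u=q$ and $\lambda=\mu$.
\begin{enumerate}[$(a)$]
\item $\|w\|+\|v\|\leq C|z|^{-1/2}$, and
\begin{align}\label{riccati}
w_x=2izw-\mu\bar q-\mu qw^2,\qquad v_x=-2izv+\mu q+\mu\bar qv^2 .
\end{align}
\item A solution of the $x$-part tends to zero as $x\to-\infty$ if and only if it is pointwise proportional to $(1,w)$. It tends to zero as $x\to+\infty$ if and only if it is pointwise proportional to $(v,1)$.
\item The Darboux transform of $q$ by $(z,(1,w))$ is $\cD_z(q)$. The transform by $(z,(v,1))$ is $\cD_{\bar z}(q)$.
\item Suppose that $q\in C([0,\tau];B_R)$ solves \eqref{dnls}. A solution of \eqref{lax} which is proportional to $(1,w)$ at one point $(x,t)$ is proportional to $(1,w)$ everywhere. The same holds for $(v,1)$.
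\end{enumerate}
\end{lemma}

\begin{proof}
Part $(a)$ is a restatement of \eqref{heq} and of the bound $\|h\|\leq3R$.

By \eqref{riccati}, the vectors $\alpha^-(1,w)$ and $\alpha^+(v,1)$ solve the $x$-part whenever
\begin{align}\label{alphax}
\alpha^-_x=(-iz+\mu qw)\alpha^-,\qquad \alpha^+_x=(iz-\mu\bar qv)\alpha^+ .
\end{align}
The two coefficients in \eqref{alphax} have real parts $\im z+O(1)$ and $-\im z+O(1)$. Thus the first solution decays at $-\infty$ and grows at $+\infty$, and the second does the opposite. They form a basis, which proves $(b)$.

For $\eta=(1,w)$ and $h=h_z(q)$, the quantities in \eqref{dGb} are
$$d=\mu e,\qquad G=\frac{\bar\mu\bar e}{\mu e},\qquad 2ib=\frac{(z-\bar z)h}{|\mu|^2e}.$$
Substitution into \eqref{darboux} gives \eqref{Ddef}. For $\eta=(v,1)$, the same three formulas hold with $(z,\mu)$ replaced by $(\bar z,\bar\mu)$, also in the definitions of $h$ and $e$. This proves $(c)$.

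In the situation of $(d)$, the functions $q$ and $w$ belong to $C^1([0,\tau];H^{k-2}(\R))$. Hence
$$Y=w_t-V_{21}+2V_{11}w+V_{12}w^2$$
is bounded in $x$. Equation \eqref{riccati} and the identity $U_t-V_x+[U,V]=0$ give $Y_x=(2iz-2\mu qw)Y$. Every nonzero solution of this equation is unbounded as $x\to-\infty$, so $Y=0$. Thus $w$ satisfies the Riccati equations of both parts of \eqref{lax}, and the claim follows from uniqueness for linear ordinary differential equations. The argument for $v$ is the same, with $x\to+\infty$.
\end{proof}

\subsection{One step}
Let $\Lambda_z$ be the Fourier multiplier with symbol
\begin{align}\label{Lambda}
\Lambda_z(\xi)=\frac{1+\xi/(2z)}{1+\xi/(2\bar z)} .
\end{align}
It is unitary on $H^k(\R)$, and $\Lambda_z^{-1}=\Lambda_{\bar z}$.

\begin{lemma}[Cancellation of the cubic terms]\label{steplemma}
For large $z\in\cS$, the map $E_z=\cD_z-\Lambda_z$ vanishes at $0$ and satisfies
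\begin{align}\label{Elip}
\|E_z(q)-E_z(q')\|\leq\frac{C}{|z|}\|q-q'\|,\qquad q,q'\in B_R .
\end{align}
Moreover, $|z|\,\|E_z(q)\|\to0$ as $z\to\infty$ in $\cS$, uniformly for $q$ in compact subsets of $B_R$.
\end{lemma}

\begin{proof}
Write $\rho=\bar z/z$ and $\kappa=1/(4z)$, so that $\rho\bar\kappa=\kappa$ and $e=1+\kappa|h|^2$. Expansion in the Banach algebra $\C+H^k(\R)$ gives
$$\frac{\bar e^2}{e^2}=1+2(\bar\kappa-\kappa)|h|^2+O(|z|^{-2}),\qquad
\frac{\bar e}{e^2}=1+(\bar\kappa-2\kappa)|h|^2+O(|z|^{-2}).$$
The remainders are $O(|z|^{-2})$ together with their Lipschitz constants as functions of $q\in B_R$. We also have $h=\cR_zq-\bar\kappa\cR_z(\bar qh^2)$ and $\rho+(1-\rho)\cR_z=\Lambda_z$. Since $\rho(\bar\kappa-\kappa)=(1-\rho)\kappa$, it follows from \eqref{Ddef} that
$$E_z(q)=(1-\rho)\Big(2\kappa|h|^2(q-h)+\bar\kappa\big(|h|^2h-\cR_z(\bar qh^2)\big)\Big)+O(|z|^{-2}).$$
This implies \eqref{Elip}. The last assertion follows from \eqref{hlimit} and the strong convergence of $\cR_z$ to the identity.
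\end{proof}

\subsection{Many steps}
Fix an integer $a\geq1$. For a large integer $N$, define
\begin{align}\label{zj}
n=2aN,\qquad r_j=N+\frac jN,\qquad z_j=(i-1)r_j,\qquad j=1,\dots,n .
\end{align}
Then $z_j\in\cS$, $\im z_j>0$, and $N\leq r_j\leq N+2a$. We write $\mu_j$ for the square root of $z_j$ in the first quadrant. From now on, constants may depend on $a$.

\begin{lemma}[Convergence to a translation]\label{translationlemma}
Let $f\in H^k(\R)$.
\begin{enumerate}[$(a)$]
\item If $f_N\to f$ in $H^k(\R)$, then $\cD_{\bar z_n}\circ\dots\circ\cD_{\bar z_1}(f_N)\to f(\cdot+a)$ in $H^k(\R)$ as $N\to\infty$.
\item For all large $N$ there is a function $p_N$ such that $\cD_{z_n}\circ\dots\circ\cD_{z_1}(p_N)=f$, and $p_N\to f(\cdot+a)$ in $H^k(\R)$.
\end{enumerate}
In both compositions, all intermediate functions have norm at most $\|f\|+1$ for large $N$.
\end{lemma}

\begin{proof}
We take $R=\|f\|+2$. Since $\im z_j/|z_j|^2=1/(2r_j)$, formula \eqref{Lambda} gives
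$$\Lambda_{\bar z_j}(\xi)=\exp\Big(\frac{i\xi}{2N}+O(N^{-2})\Big),$$
uniformly in $j$ and for $\xi$ in bounded sets. These symbols have modulus one. By dominated convergence, applying any $m\leq n$ of the operators $\Lambda_{\bar z_j}$ to $f$ produces a function $\varphi$ with
\begin{align}\label{linearshift}
\big\|\varphi-f\big(\cdot+\tfrac{m}{2N}\big)\big\|=o(1),
\end{align}
uniformly over all such products. The set $\{f(\cdot+y):0\leq y\leq a\}$ is compact. Lemma \ref{steplemma} therefore yields
\begin{align}\label{consistent}
\|E_{z_j}(\varphi)\|+\|E_{\bar z_j}(\varphi)\|=o(1/N),
\end{align}
uniformly in $j$ and $\varphi$.

To prove $(a)$, let $q_0=f_N$ and $q_j=\cD_{\bar z_j}(q_{j-1})$, and let $\varphi_0=f$ and $\varphi_j=\Lambda_{\bar z_j}\varphi_{j-1}$. As long as $q_{j-1}\in B_R$, \eqref{Elip} and \eqref{consistent} give
$$\|q_j-\varphi_j\|\leq(1+C/N)\|q_{j-1}-\varphi_{j-1}\|+o(1/N).$$
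Since $n=2aN$, induction shows that $\max_j\|q_j-\varphi_j\|=o(1)$. In particular, every $q_j$ lies in $B_{R-1}$. Now use \eqref{linearshift} with $m=n$.

To prove $(b)$, note that for $g\in B_{R-1}$ and large $N$ the map $q\mapsto\Lambda_{\bar z_j}(g-E_{z_j}(q))$ is a contraction of $B_R$. Its fixed point solves $\cD_{z_j}(q)=g$. Starting from $q_n=\varphi_n=f$, we solve $\cD_{z_j}(q_{j-1})=q_j$ in this way and put $\varphi_{j-1}=\Lambda_{\bar z_j}\varphi_j$. As long as $q_j\in B_{R-1}$,
$$(1-C/N)\|q_{j-1}-\varphi_{j-1}\|\leq\|q_j-\varphi_j\|+o(1/N).$$
As before, the construction continues down to $j=0$, and $\max_j\|q_j-\varphi_j\|=o(1)$. We take $p_N=q_0$.
\end{proof}

\section{Proof of Theorem \ref{boundaryth}: The soliton train}\label{trainsec}

\subsection{Iterated transformations}
Let $u\in\C$ and let $\boldsymbol\eta=(\eta^1,\dots,\eta^n)$ be nonzero vectors in $\C^2$. For $j=1,\dots,n$ in turn, form $G$, $b$, and $M$ from $z_j$ and the current value of $\eta^j$, and make the replacements
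\begin{align}\label{recursion}
u\mapsto G^2u+2iGb,\qquad \eta^l\mapsto M(\mu_l)\eta^l\quad\text{for $l>j$}.
\end{align}
The vectors remain nonzero, because \eqref{detM} and \eqref{zj} give
\begin{align}\label{detbound}
|\det M(\mu_l)|=|z_l-z_j|\,|z_l-\bar z_j|\geq\frac{\sqrt2}{N}\cdot2N>1 .
\end{align}
The final value of $u$ has the form
\begin{align}\label{final}
u^{[n]}=\cA_N(\boldsymbol\eta)\,u+\cB_N(\boldsymbol\eta),
\end{align}
where $\cA_N$ and $\cB_N$ are smooth and depend only on the lines $\C\eta^j$. We apply \eqref{final} pointwise to functions. If $u$ is a regular solution and $\eta^j$ solves \eqref{lax} at $\lambda=\mu_j$ for each $j$, then $u^{[n]}$ is a regular solution, by $n$ applications of Lemma \ref{darbouxlemma}.

\begin{lemma}[Iteration with decaying solutions]\label{iteratelemma}
Let $q\in B_R$ and let $N$ be large in terms of $R$. If $\eta^j=(1,w_{z_j}(q))$ for all $j$, then
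$$q^{[n]}=\cD_{z_n}\circ\dots\circ\cD_{z_1}(q).$$
If $\eta^j=(v_{z_j}(q),1)$ for all $j$, then
$$q^{[n]}=\cD_{\bar z_n}\circ\dots\circ\cD_{\bar z_1}(q).$$
In each case we assume that the intermediate functions on the right lie in $B_R$.
\end{lemma}

\begin{proof}
In the first case, rescale each $\eta^j$ by a scalar function so that it solves the $x$-part of \eqref{lax} and decays at $-\infty$. By Lemma \ref{decaylemma}$(c)$, the first step of \eqref{recursion} replaces $q$ by $q_1=\cD_{z_1}(q)$. By Lemma \ref{darbouxlemma}, the vectors $M(\mu_l)\eta^l$ solve the $x$-part for $q_1$. They are nonzero, and they decay at $-\infty$ because $M(\mu_l)$ is bounded in $x$. By Lemma \ref{decaylemma}$(b)$, they are proportional to $(1,w_{z_l}(q_1))$. The claim follows by induction. The second case is the same, with decay at $+\infty$.
\end{proof}

For general vectors, a crude bound suffices.

\begin{lemma}[Bound for the iterated transformation]\label{crudelemma}
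On the set where $1/2\leq|\eta^j|\leq2$ for all $j$, the derivatives of $\cA_N$ and $\cB_N$ of order at most $k+1$ are bounded by $e^{CN\log N}$.
\end{lemma}

\begin{proof}
We may normalize the vectors after each step. Thus $\cA_N$ and $\cB_N$ are the first two components of $\Psi_n\circ\dots\circ\Psi_1(1,0,\boldsymbol\eta)$, where $\Psi_j$ acts on $(A,B,\eta^1,\dots,\eta^n)$ by
$$A\mapsto G^2A,\qquad B\mapsto G^2B+2iGb,\qquad \eta^l\mapsto\frac{M(\mu_l)\eta^l}{|M(\mu_l)\eta^l|}\quad\text{for $l>j$},$$
and leaves the other vectors unchanged. Since $\arg\mu_j=3\pi/8$, we have $|d|\geq N^{1/2}/C$ in \eqref{dGb}. Hence $G=O(1)$, $b=O(N^{1/2})$, and $M(\mu_l)=O(N)$, together with their derivatives of any fixed order. By \eqref{detbound}, $|M(\mu_l)\eta^l|\geq1/(CN)$. Along the orbit, $|A|=1$ and $|B|\leq CN^{3/2}$, and the number of variables is $O(N)$. Therefore the derivatives of $\Psi_j$ of order at most $k+1$ have norm at most $N^C$ at each point of the orbit.

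Suppose that the $m$th derivative of $\Psi_{j-1}\circ\dots\circ\Psi_1$ has norm at most $K^m$ for $1\leq m\leq k+1$. By the chain rule, the same holds for $\Psi_j\circ\dots\circ\Psi_1$ with $K$ replaced by $CN^CK$. The lemma follows after $n=2aN$ steps.
\end{proof}

\subsection{Proof of Proposition \ref{sweepprop}}
Extend $u_0$ to $f\in H^k(\R)$ and put $g=\Phi_\tau f$. Since $g\in H^k(\R)$, we can fix an integer $a\geq1$ such that
\begin{align}\label{achoice}
\|g(\cdot+2a)\|_{H^k(I)}<\epsilon .
\end{align}
We will construct regular solutions $u_N$ which equal $u_0$ on $I$ at $t=0$ and satisfy
\begin{align}\label{goal}
u_N(\cdot,\tau)\to g(\cdot+2a)\quad\text{in $H^k(I)$ as $N\to\infty$.}
\end{align}

\subsubsection{Definition of $u_N$}
Let $p_N$ be the function of Lemma \ref{translationlemma}$(b)$. Choose a smooth function $\phi\geq0$ supported in $[-1,0]$ with $\int\phi=1$, and define
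$$\phi_N(x)=N^{-2k}\phi(N^2x),\qquad P_N(\cdot,t)=\Phi_t(p_N+\phi_N).$$
Then $\|\phi_N\|\leq C/N$. By (F1) and translation invariance,
\begin{align}\label{Plimit}
P_N(\cdot,t)\to(\Phi_tf)(\cdot+a)\quad\text{in $H^k(\R)$, uniformly for $0\leq t\leq\tau$.}
\end{align}
We fix $R=2+\max_{0\leq t\leq\tau}\|\Phi_tf\|$, take $N$ large, and write
$$w_j^0=w_{z_j}(p_N),\qquad w_j(\cdot,t)=w_{z_j}(P_N(\cdot,t)),\qquad v_j(\cdot,t)=v_{z_j}(P_N(\cdot,t)).$$
All these functions are $O(N^{-1/2})$ in $H^k(\R)$.

Let $\eta^j$ be the solution of \eqref{lax}, with potential $P_N$ and $\lambda=\mu_j$, such that
$$\eta^j(0,0)=(1,w_j^0(0)).$$
We define
$$u_N=\cA_N(\boldsymbol\eta)P_N+\cB_N(\boldsymbol\eta).$$
This is a regular solution on $\R\times[0,\tau]$.

\subsubsection{The initial state}
On $I$ we have $P_N(\cdot,0)=p_N$. Hence $\eta^j(x,0)$ is proportional to $(1,w_j^0(x))$ for $x\in I$. Formula \eqref{final} is pointwise, so Lemmas \ref{iteratelemma} and \ref{translationlemma}$(b)$ give
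$$u_N(x,0)=\big(\cD_{z_n}\circ\dots\circ\cD_{z_1}(p_N)\big)(x)=u_0(x),\qquad x\in I .$$

\subsubsection{The effect of $\phi_N$}
The purpose of $\phi_N$ is to prevent $\eta^j$ from decaying at $-\infty$. By \eqref{riccati}, the difference $\Delta=w_j(\cdot,0)-w_j^0$ satisfies
$$\Delta_x=c\,\Delta-\mu_j\phi_N\big(1+w_j(\cdot,0)^2\big),\qquad c=2iz_j-\mu_jp_N\big(w_j(\cdot,0)+w_j^0\big).$$
Here $|c|\leq CN$ and $\re c\leq-N$. On $(-\infty,-N^{-2}]$ the equation is homogeneous and $\Delta$ is bounded, so $\Delta$ vanishes there. Integration over $[-N^{-2},0]$ gives
\begin{align}\label{Delta}
\Delta(0)=-\mu_jN^{-2k-2}\big(1+O(N^{-1})\big).
\end{align}

\subsubsection{Evolution of the vectors}
Decompose
$$\eta^j=\alpha_j^-\,(1,w_j)+\alpha_j^+\,(v_j,1).$$
By Lemma \ref{decaylemma}$(d)$, each summand solves \eqref{lax}. At $(x,t)=(0,0)$,
$$\alpha_j^-=\frac{1-w_j^0v_j}{1-w_jv_j},\qquad \alpha_j^+=\frac{w_j^0-w_j}{1-w_jv_j}.$$
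Both numbers are nonzero, so $\alpha_j^\pm$ vanish nowhere. Let $\zeta_j=\alpha_j^+/\alpha_j^-$. By \eqref{Delta}, $|\zeta_j(0,0)|\geq N^{-2k-2}$ for large $N$. The two equations \eqref{lax} give
\begin{align}\label{zetax}
\partial_x\zeta_j&=\big(2iz_j-\mu_j\bar P_Nv_j-\mu_jP_Nw_j\big)\zeta_j,\\ \label{zetat}
\partial_t\zeta_j&=\big(-2V_{11}+V_{21}v_j-V_{12}w_j\big)\zeta_j .
\end{align}
The coefficient in \eqref{zetax} is $O(N)$ in $H^k(I)$. In \eqref{zetat}, the entries $V_{12}$ and $V_{21}$ are $O(N^{3/2})$, and
$$-2V_{11}=4iz_j^2+O(N)=8r_j^2+O(N).$$
The coefficient in \eqref{zetat} is thus $8N^2+O(N)$. It follows that
$$|\zeta_j(x,\tau)|\geq e^{8N^2\tau-CN},\qquad x\in I .$$
Repeated use of \eqref{zetax} then gives $\|\zeta_j(\cdot,\tau)^{-1}\|_{H^k(I)}\leq CN^ke^{-8N^2\tau+CN}$.

At time $\tau$ and on $I$, the vector $\eta^j$ is therefore proportional to $(y_j,1)$, where
$$y_j=v_j+\frac{(1-v_jw_j)\,\zeta_j^{-1}}{1+w_j\zeta_j^{-1}},$$
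and, for all large $N$,
\begin{align}\label{yv}
\max_j\|y_j-v_j\|_{H^k(I)}\leq e^{-7N^2\tau}.
\end{align}

\subsubsection{The final state}
All functions are now evaluated at $t=\tau$. For $0\leq\theta\leq1$, let $\boldsymbol\eta_\theta$ consist of the vectors $(v_j+\theta(y_j-v_j),1)$. These have length between $1$ and $2$ and are bounded in $H^k(I)$. We write $\cA_N(\boldsymbol\eta_1)-\cA_N(\boldsymbol\eta_0)$ as the integral of its $\theta$-derivative, and do the same for $\cB_N$. Lemma \ref{crudelemma}, the chain rule, and \eqref{yv} yield
$$\big\|u_N-\cA_N(\boldsymbol\eta_0)P_N-\cB_N(\boldsymbol\eta_0)\big\|_{H^k(I)}\leq e^{CN\log N-7N^2\tau}\to0 .$$
By \eqref{Plimit}, $P_N(\cdot,\tau)\to g(\cdot+a)$ in $H^k(\R)$. Lemmas \ref{translationlemma}$(a)$ and \ref{iteratelemma} now show that
$$\cA_N(\boldsymbol\eta_0)P_N+\cB_N(\boldsymbol\eta_0)=\cD_{\bar z_n}\circ\dots\circ\cD_{\bar z_1}\big(P_N(\cdot,\tau)\big)\to g(\cdot+2a)$$
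in $H^k(I)$. This proves \eqref{goal}. In view of \eqref{achoice}, Proposition \ref{sweepprop} holds with $u=u_N$ for any sufficiently large $N$. \qed

\section{Proof of Theorem \ref{boundaryth}: Rough states and small states}\label{endsec}

\subsection{Proof of Proposition \ref{smoothprop}}
Suppose that the current state lies in $H^\sigma(I)$, where $s\leq\sigma<k$. Extend it to $f\in H^\sigma(\R)$. By (F1) and (F2), the restriction of $\Phi_tf$ to $I$ is an $H^\sigma$-trajectory, and hence an $H^s$-trajectory. If $\sigma<1/2$, then by (F2) it lies in $H^{1/2}(I)$ at arbitrarily small positive times. If $\sigma\geq1/2$, then by Lemma \ref{flowlemma}$(a)$ it lies in $H^{\sigma+1/2}(I)$ at arbitrarily small positive times. We stop at such a time and repeat the procedure. After at most $2k$ steps, each as short as we wish, the state lies in $H^k(I)$. \qed

\subsection{Proof of Proposition \ref{localprop}}
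We begin with the linear equation.

\begin{lemma}[Linear control]\label{linearlemma}
For $\tau>0$, the map $f\mapsto\big(f|_I,(S(\tau)f)|_I\big)$ from $H^k(\R)$ to $H^k(I)\times H^k(I)$ is onto.
\end{lemma}

\begin{proof}
The dual of $H^k(I)$ is the space of distributions in $H^{-k}(\R)$ supported in $I$. It suffices to show that the adjoint map $(\varphi,\psi)\mapsto\varphi+S(-\tau)\psi$ is bounded below on pairs of such distributions. If it is not, there are $\varphi_m,\psi_m$ supported in $I$ with
$$\|\varphi_m\|_{H^{-k}}+\|\psi_m\|_{H^{-k}}=1,\qquad \|\varphi_m+S(-\tau)\psi_m\|_{H^{-k}}\to0 .$$
Let $\chi\in C_c^\infty(\R)$ equal $1$ near $I$. Then $\varphi_m+\chi S(-\tau)\chi\psi_m\to0$. The operator $\chi S(-\tau)\chi$ has a smooth compactly supported kernel, so it is compact on $H^{-k}(\R)$. Hence a subsequence of $\varphi_m$ converges to some $\varphi$. Since $S(-\tau)$ is unitary, the corresponding subsequence of $\psi_m$ converges to some $\psi$, and $\varphi=-S(-\tau)\psi$.

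The kernel of $S(-\tau)$ is a constant multiple of $e^{-i(x-y)^2/(4\tau)}$, and $\psi$ has compact support. Thus $S(-\tau)\psi$ is real analytic. It vanishes outside $I$, so $\varphi=\psi=0$. This contradicts the normalization.
\end{proof}

By Lemma \ref{flowlemma}$(b)$, the map $f\mapsto\big(f|_I,(\Phi_\tau f)|_I\big)$ is $C^1$ near $0$ in $H^k(\R)$. It sends $0$ to $0$, and its derivative there is the surjection of Lemma \ref{linearlemma}. Restrict it to the orthogonal complement of the kernel of this derivative and apply the inverse function theorem. Its image then contains a neighborhood of $(0,0)$. In particular, it contains $(u_0,0)$ whenever $\|u_0\|_{H^k(I)}$ is small enough. This proves Proposition \ref{localprop} and completes the proof of Theorem \ref{boundaryth}. \qed

\end{document}
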